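\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Frequency-dependent capacitance matrices and the growth of eigenvalue
multiplicities on a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast multiplicities can grow along the Laplace spectrum of a single
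smooth surface. The multiplicity of the eigenvalue $\lambda^2$ is always
$O(\lambda)$, and it is $o(\lambda)$ when the periodic geodesics have measure
zero. We prove that the second bound is optimal on every closed surface and in
every conformal class. Given any function $\varphi$ tending to infinity, we
construct a smooth metric whose periodic geodesics have measure zero and whose
multiplicities are at least $\lambda/\varphi(\lambda)$ along an infinite sequence
of frequencies. The same lower bound is reached by smooth inhomogeneous membranes
and by arbitrarily small smooth perturbations of flat tori. The proof treats thin
spherical bands as high-frequency resonators. We describe the splitting of their
modes by a frequency-dependent capacitance matrix, estimate this matrix at high
frequency, and tune the metric until it vanishes exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

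Degenerate frequencies are exceptional in wave problems. For a generic metric on
a closed surface every Laplace eigenvalue is simple \cite{uhlenbeck}, and the
familiar degeneracies come from symmetry or from arithmetic. Their size is limited
by the remainder in Weyl's law. If $m_g(\lambda)$ denotes the multiplicity of
$\lambda^2$ for a fixed smooth metric $g$, then
\begin{equation}\label{eq:upper}
  m_g(\lambda)=O(\lambda)
\end{equation}
by the theorem of Avakumovi\'c and H\"ormander \cite{avakumovic,hormander}. The
round sphere and the round projective plane attain this order. Duistermaat and
Guillemin \cite{dg} improved \eqref{eq:upper} to $o(\lambda)$ when the periodic
geodesics have measure zero, and B\'erard \cite{berard} improved it to
$O(\lambda/\log\lambda)$ in nonpositive curvature.

On all other closed surfaces, the examples are far below these bounds. The square
torus has unbounded multiplicities, but they are of size $\lambda^{o(1)}$. In
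negative Euler characteristic, we know of no earlier smooth metric whose
multiplicities are even unbounded. Branched covers of the round sphere have
multiplicities of order $\lambda$, but their metrics are singular. For a fixed
hyperbolic surface the multiplicities are expected to be very small; see
\cite{sarnak}. Zelditch \cite{zelditch} studied metrics on the sphere with the same
multiplicities as the round one, and Sogge and Zelditch \cite{sz} used a torus
containing a spherical band to saturate the sup-norm bound for eigenfunctions.
Such a band produces large clusters of nearby eigenvalues, but it does not force
them to coincide. Most other work on multiplicities fixes the index of the
eigenvalue and lets the metric or the domain vary; see, for instance,
\cite{cheng,besson,cdv87,hmn,lm,fgpp,clz}. In this paper, the metric is fixed and
the index tends to infinity. We ask whether topology, or the absence of large
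families of periodic geodesics, forces any quantitative improvement of
\eqref{eq:upper}.

We prove that neither does. For every closed surface, every conformal class and
every function $\varphi\to\infty$, there is a smooth metric $g$ in this class,
with periodic geodesics of measure zero, such that
\[
  m_g(\lambda_n)\ge \frac{\lambda_n}{\varphi(\lambda_n)}
  \qquad\text{for a sequence }\lambda_n\to\infty .
\]
Thus no rate can be added to the bound of Duistermaat and Guillemin for
multiplicities, and \eqref{eq:upper} is sharp up to the factor $\varphi$ on every
surface. It also follows that B\'erard's bound fails for arbitrarily small smooth
perturbations of some nonpositively curved metrics.

Our reduction resembles the approach of Ammari, Li, Liu, Shao and Uhlmann
\cite{allsu} to high-contrast resonators beyond the subwavelength regime. They
show that, when a degenerate nonzero interior frequency is weakly coupled to a
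non-resonant exterior, the nearby spectrum is governed by a finite matrix on the
interior eigenspace, the frequency-dependent capacitance matrix. We use a Schur
complement, given the same name by analogy, as a design tool, since the degeneracy survives in full exactly when the
reduced matrix vanishes. A smooth metric has no material contrast, so our
resonators are thin spherical bands, and the weak coupling comes from tunnelling.
The main difficulty is that the matrix has size of order $\lambda$, while the band
carries further modes at the same frequency, with couplings of every size. We
remove these modes and the exterior resonances together, by a perturbation that is
monotone on the complement of the selected modes and has almost no effect on the
selected ones.

Several ingredients are borrowed. Preserving multiplicities by
transversality is an idea of Arnold developed by Colin de Verdi\`ere
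\cite{cdv87,cdv88}, and the transversality of the eigenspaces of the round sphere
is known \cite{cdv88}; we need a quantitative form of it. Avoiding resonances by
monotonicity in a parameter goes back to Wegner \cite{wegner}, and was used in the
study of quasimodes by Hassell \cite{hassell}. Our treatment of periodic geodesics
follows the usual proof of the bumpy metric theorem \cite{anosov}.

In Section~\ref{sec:2}, we state the main theorem and show how finitely many
multiplicities can be preserved under perturbation. Section~\ref{sec:3} concerns
one spherical band: we construct its capacitance matrix, estimate it at high
frequency and make it vanish. In Section~\ref{sec:4}, we combine infinitely many
bands and derive some consequences. The appendix contains the estimate on products
of spherical harmonics.

\section{Multiplicities on a fixed surface}\label{sec:2}

In this section, we formulate the problem and introduce the notion of stability
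that is propagated through the construction.

Let $M$ be a compact connected smooth surface, orientable or not. If $M$ has a
boundary, we impose either the Dirichlet or the Neumann condition. All functions
are real-valued. For a smooth metric $g$, we set
$m_g(\lambda):=\dim\ker(-\Delta_g-\lambda^2)$. If $\rho>0$, the eigenvalue problem
for the conformal metric $\rho g$ is
\[
  -\Delta_g u=E\rho u .
\]
A \emph{flat cylinder} is an open subset of the interior of $M$ isometric to the
product of an interval and a circle. When $M$ is closed, we regard geodesic flows
as flows on the bundle $\mathbb SM=(TM\setminus0)/\R_+$ of directions, on which we
fix a smooth measure $|\cdot|$ and a distance $d$. We call $g$ \emph{aperiodic} if
its periodic directions form a null set.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ contain a flat cylinder $\mc C_0$, and let
$\varphi:(0,\infty)\to(0,\infty)$ tend to infinity at infinity. Every $C^\infty$
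neighborhood of $g_0$ contains a smooth metric $g$, conformal to $g_0$, such that
\begin{equation}\label{eq:main}
  m_g(\lambda_n)\ge\frac{\lambda_n}{\varphi(\lambda_n)}
  \qquad\text{for a sequence }\lambda_n\to\infty .
\end{equation}
Moreover, one can impose either of the following conditions:
\begin{enumerate}
\item[(i)] $g=g_0$ outside $\mc C_0$;
\item[(ii)] $g$ is aperiodic, provided that $M$ is closed.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
Every conformal class on $M$ contains a smooth metric satisfying \eqref{eq:main}.
If $M$ is closed, this metric can be chosen aperiodic.
\end{corollary}

\begin{proof}
In an isothermal coordinate $z$, write $z=r_1e^{s+\mathrm i\theta}$ with $r_1$
small. On the annulus $|s|<1$, the metric is a positive multiple of
$\dd s^2+\dd\theta^2$. A conformal change supported near this annulus makes it a
flat cylinder, and Theorem~\ref{thm:main} applies.
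\end{proof}

\begin{remark}
For an aperiodic metric on a closed surface, the number of eigenvalues up to
$\lambda^2$ is $\operatorname{Area}(M)\lambda^2/(4\pi)+o(\lambda)$ \cite{dg}, so
that $m_g(\lambda)=o(\lambda)$. Corollary~\ref{cor:all} is therefore optimal in
this class. For a smooth planar domain, it gives a membrane with a smooth positive
density whose frequencies satisfy \eqref{eq:main}.
\end{remark}

We next show how multiplicities that have already been created can be kept. For an
eigenvalue $E$, let $K_E$ be its eigenspace and $\Sym(K_E)$ the space of symmetric
bilinear forms on $K_E$.

\begin{definition}
Let $\mc O$ be an open subset of the interior of $M$. A finite set $\mc E$ of
positive eigenvalues of $g$ is \emph{stable in $\mc O$} if the linear map
\[
  C_c^\infty(\mc O)\to\bigoplus_{E\in\mc E}\Sym(K_E),\qquad
  w\mapsto\Bigl((u,u')\mapsto\int_M wuu'\,\dd A_g\Bigr)_{E\in\mc E},
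\]
is surjective. The empty set is stable in the empty set.
\end{definition}

Replacing $\dd A_g$ by another smooth positive density does not affect this
property.

\begin{lemma}\label{lem:persist}
Assume that $\mc E$ is stable in $\mc O$. There exist a finite-dimensional space
$W\subset C_c^\infty(\mc O)$, a ball $\mc U$ around $0$ in $L^2(M)$, and a smooth
map $R:\mc U\to W$ with $R(0)=0$, whose first two derivatives, as maps into
$L^\infty$, are bounded by a constant $C_0$, with the following properties. If
$w\in\mc U$ is smooth and $g_w:=(1+w+R(w))g$ is a metric, then
\begin{enumerate}
\item[(a)] each $E\in\mc E$ is an eigenvalue of $g_w$ with unchanged multiplicity,
and $\mc E$ is stable in $\mc O$ for $g_w$;
\item[(b)] for every $w'\in L^2(M)$, one has
$\int_M(w'+DR(w)w')\,uu'\,\dd A_g=0$ whenever $u,u'$ are eigenfunctions of $g_w$
with the same eigenvalue $E\in\mc E$.
\end{enumerate}
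\end{lemma}

\begin{proof}
Let $H$ be the form domain of the Laplacian. Since $H\subset L^4$, the form
\[
  a_{E,w}(u,u'):=\int_M\bigl(\nabla u\cdot\nabla u'-E(1+w)uu'\bigr)\,\dd A_g
\]
is bounded on $H$ and depends affinely and continuously on $w\in L^2$. Let
$H_E\subset H$ be the $L^2$-orthogonal complement of $K_E$. The restriction of
$a_{E,w}$ to $H_E$ is invertible for $w=0$, and hence for small $w$. For
$u\in K_E$, there is thus a unique $u^w\in u+H_E$ such that $a_{E,w}(u^w,\cdot)$
vanishes on $H_E$. Set $F_E(w)(u,u'):=a_{E,w}(u^w,u'^w)$. The map $u\mapsto u^w$
is an isomorphism from $\ker F_E(w)$ onto $\ker a_{E,w}$. Moreover, $F_E(0)=0$
and, because the derivative of $u^w$ lies in $H_E$,
\begin{equation}\label{eq:DF}
  DF_E(w)[w'](u,u')=-E\int_M w'u^wu'^w\,\dd A_g .
\end{equation}
Let $F=(F_E)_{E\in\mc E}$. By stability, $DF(0)$ is bijective on some subspace
$W\subset C_c^\infty(\mc O)$. The implicit function theorem gives $R$ with
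$F(w+R(w))=0$. On a sufficiently small ball, the derivatives of $R$ are bounded
and $DF(w+R(w))$ remains bijective on $W$. In view of \eqref{eq:DF}, this proves
(a). Differentiating the identity $F(w+R(w))=0$ proves (b).
\end{proof}

\section{Frequency-dependent capacitance matrix of a spherical band}\label{sec:3}

We now add one large multiplicity to a stable set. The resonator and its interior
modes are described in Section~\ref{sec:interior}. In Section~\ref{sec:exterior},
we make all the remaining modes non-resonant, and in Section~\ref{sec:reduction},
we reduce the eigenvalue problem to a matrix and find a zero of this matrix.

Throughout this section, $\mc E$ is stable in $\mc O$ for a metric $g$, and $R$
and $C_0$ are given by Lemma~\ref{lem:persist}. We assume that $g$ has a flat
cylinder
\[
  \mc C=\{(s,\theta):|s|<b,\ \theta\in\R/2\pi\Z\},\qquad g=\dd s^2+\dd\theta^2,
\]
disjoint from $\mc O$. We also fix an integer $k\ge0$ and a number $\eta\in(0,1)$.

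\subsection{The limiting operator and the interior problem}\label{sec:interior}

Choose $0<a<b/5$ such that $16C_0\sqrt{\pi a}\le1/2$. Let
$\beta\in C_c^\infty(-5,5)$ be equal to $1$ on $[-4,4]$. For a positive integer
$q$, set
\[
  w_0:=\beta(s/a)\bigl(\sech^2(s/q)-1\bigr),\qquad
  \rho:=1+w_0+R(w_0),\qquad g_1:=\rho g .
\]
Since $w_0\to0$ in $C^\infty$ as $q\to\infty$, we can fix $q$ such that
$w_0\in\mc U$ and $\|\rho-1\|_{C^k}<\eta/2$. On the band $\mc B:=\{|s|<4a\}$, we
then have
\begin{equation}\label{eq:round}
  g_1=\sech^2(s/q)\,(\dd s^2+\dd\theta^2).
\end{equation}

For a small $v\in C_c^\infty(\mc B)$, put
$T(v):=\rho^{-1}\bigl(R(w_0+\rho v)-R(w_0)\bigr)$, so that
\begin{equation}\label{eq:gv}
  g_{w_0+\rho v}=(1+v+T(v))\,g_1 .
\end{equation}
Let $T_1$ be the derivative of $T$ at $0$. Both $T(v)$ and $T_1v$ are supported in
$\mc O$. Since $1/2\le\rho\le2$ and $\mc B$ has $g$-area $16\pi a$, our choice of
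$a$ gives
\begin{equation}\label{eq:T}
  \|T_1v\|_\infty\le\tfrac12\|v\|_\infty,\qquad
  \|T(v)-T_1v\|_\infty\le C\|v\|_\infty^2 .
\end{equation}

For $s\in\R$ and $\theta\in\R/2\pi q\Z$, formula \eqref{eq:round} is the round
metric of radius $q$ in Mercator coordinates. Let $\Sigma$ be the quotient of this
sphere by the rotation $\theta\mapsto\theta+2\pi$. Functions on $\Sigma$, and
their Sobolev norms, are understood through their invariant lifts to the sphere.
We identify $\mc B$ with the corresponding band of $\Sigma$. In the rest of this
section, integrals and $L^2$ norms refer to $(M,g_1)$ or to $\Sigma$, which agree
on $\mc B$.

Let $\ell$ be a large integer. Constants $C$ may depend on everything fixed so
far, but not on $\ell$, and $O(\ell^{-\infty})$ means $O(\ell^{-j})$ for every
$j$. Set
\[
  E_0:=\frac{\ell(\ell+1)}{q^2},\qquad \mc H:=\ker(-\Delta_\Sigma-E_0).
\]
The space $\mc H$ consists of the invariant spherical harmonics of degree $\ell$.
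Its complexification has one mode proportional to $e^{\mathrm i\nu\theta}$ for each
integer $|\nu|\le\ell/q$. Every other eigenvalue of $\Sigma$ is of the form
$\ell'(\ell'+1)/q^2$ and lies at distance at least $(\ell+\ell'+1)/q^2$ from
$E_0$. Hence the inverse $G$ of $-\Delta_\Sigma-E_0$ on $\mc H^\perp$, extended by
zero on $\mc H$, satisfies
\begin{equation}\label{eq:G}
  \|G\|_{H^{-1}(\Sigma)\to L^2(\Sigma)}\le C .
\end{equation}

Let $X\subset L^2(\Sigma)$ be the space of functions that contain only angular
frequencies $|\nu|\ge\sqrt{E_0}\,\sech(a/(2q))$. The selected interior modes are
the elements of $Q:=\mc H\cap X$. Counting the admissible $\nu$, we find
\begin{equation}\label{eq:dim}
  \dim Q=2c\sqrt{E_0}+O(1),\qquad c:=1-\sech\bigl(a/(2q)\bigr)>0 .
\end{equation}

The next lemma, proved in the appendix, says that every matrix on the interior
eigenspace is produced by a function of polynomial size. Here and below, $\|S\|$
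is the operator norm.

\begin{lemma}\label{lem:products}
There is a linear map $S\mapsto v_S$ from the symmetric operators on $\mc H$ to
$C^\infty(\Sigma)$ such that
\[
  \int_\Sigma v_S\,hh'=\langle Sh,h'\rangle\quad(h,h'\in\mc H),\qquad
  \|v_S\|_{C^j}\le C_j\ell^{j+2}\|S\|\quad(j\ge0).
\]
If $S$ commutes with all translations in $\theta$, then $v_S$ depends only on $s$.
\end{lemma}

Operators on $Q$ are extended by zero to $\mc H$. Let $\Pi$ be the orthogonal
projection of $\mc H$ onto $Q$, and let $v_*:=v_{I-\Pi}$. This function depends
only on $s$, and $\|v_*\|_\infty\le C\ell^2$. For $Y\in Q$, the product $v_*Y$
belongs to $X$ and is orthogonal to $\mc H$. Therefore $Z_Y:=G(v_*Y)$ satisfies
\begin{equation}\label{eq:Z}
  Z_Y\in X,\qquad(-\Delta_\Sigma-E_0)Z_Y=v_*Y,\qquad\|Z_Y\|\le C\ell^2\|Y\| .
\end{equation}

\begin{lemma}\label{lem:decay}
Uniformly over unit vectors $Y\in Q$,
\[
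  \|Y\|_{H^1(|s|>2a)}+\|Z_Y\|_{H^1(|s|>2a)}=O(\ell^{-\infty}).
\]
\end{lemma}

\begin{proof}
Let $y\in X$ be smooth and set $f:=(-\Delta_\Sigma-E_0)y$. Let $\zeta=\zeta(s)$ be
a cutoff that vanishes for $|s|\le a$ and equals $1$ for large $|s|$. Integration
by parts gives
\begin{equation}\label{eq:agmon}
  \|\nabla(\zeta y)\|^2-E_0\|\zeta y\|^2
  =\langle\zeta f,\zeta y\rangle+\int_\Sigma|\nabla\zeta|^2y^2 .
\end{equation}
Keeping only the angular derivative and using $y\in X$, we see that the left-hand
side is at least
\[
  E_0\bigl(\sech^2(a/(2q))-\sech^2(a/q)\bigr)\iint\zeta^2y^2\,\dd s\,\dd\theta
  \ge C^{-1}\ell^2\|\zeta y\|^2 .
\]
Thus $\|\zeta y\|\le C\ell^{-2}\|\zeta f\|
+C\ell^{-1}\|y\|_{L^2(\supp\nabla\zeta)}$. We iterate this inequality with nested
cutoffs, and use \eqref{eq:agmon} once more to bound the gradient. For
$a\le t<t'$ and every $j$, this yields
\[
  \|y\|_{H^1(|s|>t')}\le C_j\bigl(\|f\|_{L^2(|s|>t)}+\ell^{-j}\|y\|\bigr).
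\]
Apply this first to $y=Y$, with $f=0$ and $(t,t')=(a,3a/2)$, and then to $y=Z_Y$,
with $f=v_*Y$ and $(t,t')=(3a/2,2a)$.
\end{proof}

\subsection{Exterior non-resonance}\label{sec:exterior}

Fix a cutoff $\chi=\chi(s)$ with values in $[0,1]$, equal to $1$ for $|s|\le2a$
and supported in $|s|<3a$. Let $P$ be the orthogonal projection of $L^2(M)$ onto
$\chi Q$, and set $P':=I-P$ and $H_0:=-\Delta_{g_1}-E_0$. By
Lemma~\ref{lem:decay}, the map $Y\mapsto\chi Y$ is an isometry on $Q$ up to
$O(\ell^{-\infty})$, and
\begin{equation}\label{eq:quasi}
  \|H_0P\|=O(\ell^{-\infty}).
\end{equation}

We introduce the small parameters
\[
  \delta:=\ell^{-5},\qquad\tau_0:=\ell^{-k-30}.
\]
For $\tau\in[\tau_0,2\tau_0]$ and a symmetric operator $S$ on $Q$ with
$\|S\|\le\tau_0^{3/2}$, define $E$ and $v\in C_c^\infty(\mc B)$ by
\begin{equation}\label{eq:v}
  E:=E_0+\tau,\qquad Ev:=-\tau\chi+\tau\delta\chi v_*+\chi v_S .
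\end{equation}
The first term of $Ev$ cancels the shift of $E$ where the selected modes live, the
second detunes the other modes of the band, and the third is the control. By
Lemma~\ref{lem:products}, $\|Ev\|_\infty\le C\tau_0$, and $\|v\|_{C^k}\to0$ as
$\ell\to\infty$.

The eigenspace of the metric \eqref{eq:gv} at $E$ is the kernel of
$L:=-\Delta_{g_1}-E(1+v+T(v))$. Using \eqref{eq:T}, we write
\begin{equation}\label{eq:L}
  L=H_0-\tau V-\chi v_S-r,\qquad
  V:=1-\chi-T_1\chi+\delta\bigl(\chi v_*+T_1(\chi v_*)\bigr).
\end{equation}
The function $V$ is independent of $\tau$ and $S$, and $\|V\|_\infty\le2$ for
large $\ell$. The remainder $r=T_1(\chi v_S)+O(\tau_0^2)$ is supported in $\mc O$,
depends continuously on $S$, and satisfies
\begin{equation}\label{eq:r}
  \|\chi v_S\|_\infty+\|r\|_\infty\le C\ell^2\tau_0^{3/2}.
\end{equation}

Although $V$ need not be nonnegative, it is positive on every approximate
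eigenfunction that is orthogonal to the selected modes.

\begin{lemma}\label{lem:positive}
Let $\ell$ be large, and let $u$ belong to the domain of $H_0$, with $\|u\|=1$,
$Pu=0$ and $\|H_0u\|\le\ell^{-3}$. Then $\int_MVu^2\ge\delta/2$.
\end{lemma}

\begin{proof}
Let $x^2:=\int_M(1-\chi)u^2$, with $0\le x\le1$. Choose $\chi_1(s)\in[0,1]$ equal
to $1$ for $|s|\le3a$ and supported in $\mc B$, and regard $y:=\chi_1u$ as a
function on $\Sigma$. Then
\[
  (-\Delta_\Sigma-E_0)y=\chi_1H_0u-2\operatorname{div}(u\nabla\chi_1)+u\Delta\chi_1 .
\]
Since $\chi=0$ on $\supp\nabla\chi_1$, the right-hand side has $H^{-1}$ norm at
most $C(x+\ell^{-3})$. Write $y=h+e$ with $h\in\mc H$ and $e\perp\mc H$. By
\eqref{eq:G},
\[
  \|e\|\le C(x+\ell^{-3}).
\]
Also, $1-x^2\le\|y\|^2\le1$, and hence $\|h\|^2\ge1-x^2-\|e\|$. For a unit vector
$Y\in Q$, the condition $Pu=0$ and Lemma~\ref{lem:decay} give
\[
  \langle h,Y\rangle=\langle u,\chi_1Y\rangle
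  =\langle u,(\chi_1-\chi)Y\rangle=O(\ell^{-\infty}).
\]
Thus $\|\Pi h\|=O(\ell^{-\infty})$. By the definition of $v_*$, we have
$\int_\Sigma v_*h^2=\|h\|^2-\|\Pi h\|^2$. Since $\chi u^2=\chi y^2$, it follows
that
\[
  \int_M\chi v_*u^2
  \ge\int_\Sigma v_*h^2-\|v_*\|_\infty\bigl(2\|e\|+x^2\bigr)
  \ge1-C\ell^2(x+\ell^{-3}).
\]
The functions $T_1\chi$ and $T_1(\chi v_*)$ are supported in $\mc O$, where
$\chi=0$. Therefore \eqref{eq:T} gives $1-\chi-T_1\chi\ge(1-\chi)/2$ and
$\int_MT_1(\chi v_*)u^2\ge-C\ell^2x^2$. Combining these bounds and minimizing over
$x$, we obtain
\[
  \int_MVu^2\ge\frac{x^2}{2}+\delta\bigl(1-C\ell^2x-C\ell^{-1}\bigr)
  \ge\delta\Bigl(1-\frac C\ell-\frac{C^2\delta\ell^4}{2}\Bigr).
\]
Since $\delta=\ell^{-5}$, this is at least $\delta/2$ for large $\ell$.
\end{proof}

\begin{proposition}\label{prop:nonresonance}
For every sufficiently large $\ell$, there is $\tau\in[\tau_0,2\tau_0]$ such that,
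for all $\|S\|\le\tau_0^{3/2}$, the operator $B:=P'LP'$ on $\ran P'$ is invertible
and
\begin{equation}\label{eq:B}
  \|B^{-1}\|\le2\ell^8\tau_0^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Consider $B_\tau:=P'(H_0-\tau V)P'$ on $\ran P'$. Since $\ran P$ is a
finite-dimensional subspace of the domain of $H_0$, this operator is self-adjoint
with compact resolvent. It depends affinely on $\tau$ through a bounded operator.
By the Rellich--Kato theorem \cite[Theorem VII.3.9]{kato}, all its eigenvalues,
with multiplicity, are given by analytic branches $\mu_i(\tau)$ with analytic unit
eigenvectors $u_i(\tau)$. These satisfy
\[
  \mu_i'(\tau)=-\int_MVu_i(\tau)^2,\qquad|\mu_i'(\tau)|\le2 .
\]

Set $\gamma:=\ell^{-8}\tau_0$, and consider a branch with $|\mu_i|\le\gamma$
somewhere in $[\tau_0,2\tau_0]$. Then $|\mu_i|\le3\tau_0$ on the whole interval.
From
\[
  H_0u_i=\mu_iu_i+\tau P'Vu_i+PH_0u_i
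\]
and \eqref{eq:quasi}, we get $\|H_0u_i\|\le C\tau_0\le\ell^{-3}$.
Lemma~\ref{lem:positive} yields $\mu_i'\le-\delta/2$ throughout the interval. The
set of $\tau$ for which $|\mu_i(\tau)|\le\gamma$ thus has length at most
$4\gamma/\delta$.

By the min-max principle at $\tau=\tau_0$, the number of such branches does not
exceed the number of eigenvalues of $-\Delta_{g_1}$ below $E_0+1$. By Weyl's law,
this is at most $C\ell^2$. The excluded values of $\tau$ have total length at most
$4C\ell^2\gamma/\delta=4C\tau_0/\ell<\tau_0$. Hence
$\|B_\tau^{-1}\|\le\gamma^{-1}$ for some $\tau\in[\tau_0,2\tau_0]$. Finally,
\eqref{eq:L} and \eqref{eq:r} give
$\|B-B_\tau\|\le C\ell^2\tau_0^{3/2}\le\gamma/2$, and a Neumann series proves
\eqref{eq:B}.
\end{proof}

\subsection{Finite-dimensional reduction}\label{sec:reduction}

From now on, $\tau$ is fixed as in Proposition~\ref{prop:nonresonance}. We correct
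the selected modes to first order in the detuning by setting
\[
  \Psi:Q\to L^2(M),\qquad\Psi Y:=\chi\,(Y+\tau\delta Z_Y).
\]
By \eqref{eq:Z}, we have $\|\Psi Y-\chi Y\|\le\tau_0\|Y\|$ for large $\ell$.

\begin{definition}
The \emph{frequency-dependent capacitance matrix} of the band at $E$ is the
symmetric operator on $Q$ given by
\begin{equation}\label{eq:F}
  \mc F(S):=\Psi^*L\Psi-(P'L\Psi)^*B^{-1}(P'L\Psi).
\end{equation}
\end{definition}

\begin{remark}
This Schur complement corresponds to the exact reduced matrix of
\cite[Section 3.3]{allsu}. Its second term contains the response of the rest of the
surface. In \cite{allsu}, the reduction is expanded in the contrast at a fixed
frequency, and the remainder is not controlled uniformly at high frequency. Here
the frequency and $\dim Q$ both tend to infinity, and
Proposition~\ref{prop:nonresonance} provides the required control.
\end{remark}

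\begin{theorem}\label{thm:reduction}
Let $\ell$ be sufficiently large. The map $\mc F$ is continuous on the ball
$\|S\|\le\tau_0^{3/2}$, and
\begin{equation}\label{eq:Fest}
  \|\mc F(S)+S\|\le C\ell^{12}\tau_0^2 .
\end{equation}
Moreover, the map $Y\mapsto u_Y:=\Psi Y-B^{-1}P'L\Psi Y$ is an isomorphism from
$\ker\mc F(S)$ onto $\ker L$, and
\begin{equation}\label{eq:mode}
  \|u_Y-\chi Y\|\le C\ell^{10}\tau_0^{1/2}\|Y\|\qquad(Y\in Q).
\end{equation}
In particular, there exists $S$ in this ball such that $\mc F(S)=0$, and then
$\dim\ker L=\dim Q$.
\end{theorem}

\begin{proof}
Continuity follows from \eqref{eq:L} and \eqref{eq:B}. The map
$P\Psi:Q\to\chi Q$ is bijective, since it is close to $Y\mapsto\chi Y$. Hence
$L^2(M)$ is the direct sum of $\ran\Psi$ and $\ran P'$. Write an element of the
domain of $L$ as $u=\Psi Y+u'$ with $u'\in\ran P'$. Then $Lu=0$ if and only if
$P'Lu=0$ and $\Psi^*Lu=0$. The first equation says that $u=u_Y$, and the second
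then reads $\mc F(S)Y=0$. This proves the correspondence between the kernels.

Let $Y\in Q$ be a unit vector. On $\supp\chi$, we have $V=1-\chi+\delta\chi v_*$
and $r=0$. By \eqref{eq:Z} and Lemma~\ref{lem:decay}, the following identities
hold in $L^2(M)$:
\begin{align*}
  H_0\Psi Y&=\tau\delta\chi v_*Y+O(\ell^{-\infty}),\\
  \tau V\Psi Y&=\tau\delta\chi v_*(Y+\tau\delta Z_Y)+O(\ell^{-\infty}).
\end{align*}
The terms of first order in $\tau$ cancel, and
$\delta^2\|v_*Z_Y\|\le C\ell^{-6}$. Together with \eqref{eq:r}, this gives
\begin{equation}\label{eq:LPsi}
  L\Psi Y=-\chi^2v_SY+O(\tau_0^2),\qquad
  \|L\Psi\|\le C\ell^2\tau_0^{3/2}.
\end{equation}
For unit vectors $Y,Y'\in Q$, Lemmas~\ref{lem:products} and \ref{lem:decay} now
yield
\[
  \langle L\Psi Y,\Psi Y'\rangle
  =-\int_\Sigma\chi^3v_SYY'+O(\tau_0^2)
  =-\langle SY,Y'\rangle+O(\tau_0^2).
\]
By \eqref{eq:B} and \eqref{eq:LPsi}, the second term of \eqref{eq:F} has norm at
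most $C\ell^8\tau_0^{-1}\ell^4\tau_0^3$. This proves \eqref{eq:Fest}. The same two
estimates give \eqref{eq:mode}.

Since $\tau_0^{1/2}\le\ell^{-15}$, the right-hand side of \eqref{eq:Fest} is less
than $\tau_0^{3/2}$ for large $\ell$. Thus $S\mapsto S+\mc F(S)$ maps the closed
ball $\|S\|\le\tau_0^{3/2}$ continuously into itself. By Brouwer's theorem, it has
a fixed point, which is a zero of $\mc F$.
\end{proof}

The estimate \eqref{eq:mode} on the eigenmodes shows that the new eigenvalue can
be added to the stable set.

\begin{corollary}\label{cor:step}
Under the assumptions of this section, there is $c>0$ with the following property.
For arbitrarily large values of $\lambda$, there exists
$\widetilde w\in C_c^\infty(\mc O\cup\mc C)$ with $\|\widetilde w\|_{C^k}<\eta$
such that, for the metric $(1+\widetilde w)g$,
\begin{enumerate}
\item[(i)] the elements of $\mc E$ are eigenvalues with unchanged multiplicities;
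\item[(ii)] $\lambda^2$ is an eigenvalue of multiplicity at least $c\lambda$;
\item[(iii)] $\mc E\cup\{\lambda^2\}$ is stable in $\mc O\cup\mc C$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\ell$ be large, let $S$ be a zero of $\mc F$, and let $E$ and $v$ be given by
\eqref{eq:v}. Set $\lambda:=\sqrt E$, $w:=w_0+\rho v$ and
$\widetilde w:=w+R(w)$. Since $\|v\|_{C^k}\to0$ and $W$ is finite-dimensional, we
have $w\in\mc U$ and $\|\widetilde w\|_{C^k}<\eta$ for large $\ell$.
Lemma~\ref{lem:persist}(a) gives (i), while Theorem~\ref{thm:reduction} and
\eqref{eq:dim} give (ii).

By Lemma~\ref{lem:persist}(a), all forms on the old eigenspaces are attained. To
prove (iii), it remains to attain every form on the new eigenspace by a function
that gives zero on the old ones. For a symmetric operator $S'$ on $Q$, let
\[
  w':=\rho\chi v_{S'},\qquad w'':=w'+DR(w)w'\in C_c^\infty(\mc O\cup\mc C).
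\]
By Lemma~\ref{lem:persist}(b), $w''$ gives the zero form on each old eigenspace.
We have $\|w''\|_\infty\le C\ell^2\|S'\|$, and $w''=w'$ on $\mc B$. For unit
vectors $Y,Y'\in Q$, estimate \eqref{eq:mode} and Lemmas~\ref{lem:products} and
\ref{lem:decay} therefore yield
\[
  \int_Mw''u_Yu_{Y'}\,\dd A_g
  =\langle S'Y,Y'\rangle+O\bigl(\ell^{12}\tau_0^{1/2}\bigr)\|S'\| .
\]
The linear map that sends $S'$ to this form is within $o(1)$ of the identity, so
it is surjective.
\end{proof}

\section{Infinitely many resonators}\label{sec:4}

We now iterate Corollary~\ref{cor:step} in a sequence of disjoint cylinders. Each
spherical band carries an open set of periodic directions. To obtain an aperiodic
metric, we destroy these after each step, while keeping the multiplicities.

\subsection{Generic absence of periodic geodesics}

In this subsection, $M$ is closed. We use the following consequence of Fatou's
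lemma: if $\mc P(w)\subset\mathbb SM$ is a family of sets with closed graph in
$(w,\xi)$, then $w\mapsto|\mc P(w)|$ is upper semicontinuous. In particular, the
measure of the set of directions with a period at most $n$ is upper semicontinuous
in the $C^2$ topology on metrics, because periods are locally bounded below.

\begin{lemma}\label{lem:aperiodic}
Let $\mc E$ be stable in $\mc O$ for $g$, and let $\mc Z$ be a closed flat
cylinder disjoint from $\mc O$. There are functions $w$, vanishing on $\mc Z$ and
arbitrarily small in $C^\infty$, for which $g_w$ is aperiodic.
\end{lemma}

\begin{proof}
Let $\mc X$ be a $C^2$-small open neighborhood of $0$ in the Fr\'echet space of
smooth functions vanishing on $\mc Z$. Denote by $\Phi^t_w$ the geodesic flow of
$g_w$, and choose $r_0>0$ smaller than every period of these flows. Let
$\mc P_j(w)$ be the set of directions $\xi$ for which there is $T\in[r_0,j]$ such
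that
\[
  \Phi_w^T\xi=\xi,\qquad
  d(\Phi_w^t\xi,\xi)\ge1/j\quad\text{for }r_0\le t<T/2,
\]
and such that the geodesic reaches a point at $g$-distance at least $1/j$ from
$\mc Z$ during $[0,T]$. These conditions are closed in $(w,\xi,T)$, and they force
$T$ to be the least period. A closed geodesic contained in $\mc Z$ is one of its
parallel circles, and the corresponding directions form a null set. Every other
periodic direction lies in some $\mc P_j(w)$. By semicontinuity and Baire's
theorem, it suffices to show that, for each $j$, the condition $|\mc P_j(w)|=0$ is
dense in $\mc X$.

Fix $w\in\mc X$ and a pair $(\xi,T)$ as above. The geodesic has finitely many
self-intersections, so it passes exactly once, at a time in $(0,T)$, through some
point outside $\mc Z$. In Fermi coordinates $(x_1,x_2)$ at this point, with $x_2$
normal to the geodesic, let
\[
  w'_\varepsilon:=\varepsilon^{-1}x_2\,\beta_1(x_1/\varepsilon)\,
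  \beta_1(x_2/\varepsilon),
\]
where $\beta_1\ge0$ is smooth, compactly supported and equal to $1$ near $0$. Then
$\|w'_\varepsilon\|_{L^2}=O(\varepsilon)$, so $DR(w)w'_\varepsilon\to0$ in
$C^\infty$. When $w$ varies in the direction $w'_\varepsilon$, the normal
displacement $J$ of the geodesic issued from $\xi$ solves the forced Jacobi
equation
\[
  J''+KJ=\frac12\,\partial_n
  \frac{w'_\varepsilon+DR(w)w'_\varepsilon}{1+w+R(w)},\qquad J(0)=J'(0)=0,
\]
where $K$ is the curvature of $g_w$. As $\varepsilon\to0$, the right-hand side
tends to a nonzero multiple of a Dirac mass. Thus $(J(T),J'(T))\ne(0,0)$ for small
$\varepsilon$. In other words, the derivative of $\Phi_w^T\xi$ in the direction
$w'_\varepsilon$ is not tangent to the flow.

The pairs $(\xi,T)$ form a compact set, so finitely many directions
$w'_1,\dots,w'_p$ suffice for all of them. Put $w(z):=w+\sum_iz_iw'_i$ for
$z\in\R^p$. Near each point $(0,\xi,T)$, the equation $\Phi^T_{w(z)}\xi=\xi$ has
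rank at least two, as one sees by differentiating in $T$ and in a suitable $z_i$.
Its solutions therefore lie locally in a submanifold of dimension $p+2$ of the
space of triples $(z,\xi,T)$. By compactness and closedness, finitely many such
submanifolds contain all the relevant triples with $z$ small. Their projections to
the $(p+3)$-dimensional space of pairs $(z,\xi)$ are null sets. Fubini's theorem
gives $|\mc P_j(w(z))|=0$ for almost every small $z$.
\end{proof}

\subsection{Construction of the metric}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplying $g_0$ by a constant and changing $\varphi$ accordingly, we may assume
that $\mc C_0$ has circumference $2\pi$. We may also assume that it contains
$\{0\le s\le b_0\}$ for some $b_0>0$. For $n\ge1$, set
\[
  \mc C_n:=\{2^{-n}b_0<s<2^{1-n}b_0\},\qquad
  \mc O_n:=\bigcup_{i=1}^n\mc C_i,\qquad
  \mc Z_n:=\{0\le s\le2^{-n}b_0\}.
\]
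We construct metrics $g^{(n)}=\rho_ng_0$, starting from $\rho_0=1$, and
frequencies $\lambda_n\ge n$ with the following properties:
\begin{enumerate}
\item[(1)] $\rho_n=1$ on $\mc Z_n$;
\item[(2)] $\{\lambda_1^2,\dots,\lambda_n^2\}$ is stable in $\mc O_n$ for
$g^{(n)}$;
\item[(3)] $m_{g^{(n)}}(\lambda_i)\ge\lambda_i/\varphi(\lambda_i)$ for $i\le n$.
\end{enumerate}

Given $g^{(n-1)}$, apply Corollary~\ref{cor:step} in the flat cylinder $\mc C_n$,
with any desired $k$ and $\eta$. The constant $c$ is determined before the
frequency is chosen, so we can take $\lambda_n\ge n$ with
$1/\varphi(\lambda_n)\le c$. The resulting metric satisfies (1)--(3). In case (i)
of the theorem, we call it $g^{(n)}$; it equals $g_0$ outside $\mc C_0$. In case
(ii), we perturb it once more by Lemma~\ref{lem:aperiodic}, with $\mc Z=\mc Z_n$,
so that $g^{(n)}$ is aperiodic. Lemma~\ref{lem:persist}(a) shows that (2) and (3)
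are preserved, and (1) is preserved because $R$ takes values in
$C_c^\infty(\mc O_n)$.

At each step, $\rho_n-\rho_{n-1}$ can be made as small as we wish in any given
$C^k$ norm. We can therefore arrange that $\rho_n$ converges in $C^\infty$ to a
positive function $\rho_\infty$, and that $g:=\rho_\infty g_0$ lies in the
prescribed neighborhood of $g_0$. By the min-max principle, the $j$th eigenvalue
of $g^{(n)}$ converges to that of $g$, for every $j$. For fixed $i$, the indices
at which $\lambda_i^2$ occurs in the spectrum of $g^{(n)}$ remain bounded, and
hence are constant along a subsequence. Thus (3) passes to the limit and gives
\eqref{eq:main}.

In case (ii), semicontinuity gives a $C^2$ neighborhood of $g^{(n)}$ in which the
directions with a period at most $n$ have measure less than $1/n$. We take all
later perturbations so small that $g$ lies in this neighborhood. Since this holds
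for every $n$, the metric $g$ is aperiodic.
\end{proof}

\subsection{Some consequences}

\begin{corollary}
Fix $\varphi\to\infty$.
\begin{enumerate}
\item[(i)] Every flat metric on the two-torus is a $C^\infty$ limit of metrics
satisfying \eqref{eq:main}.
\item[(ii)] On every closed orientable surface of genus at least two, some metric
of nonpositive curvature is a $C^\infty$ limit of metrics satisfying
\eqref{eq:main}.
\item[(iii)] On every closed orientable surface, the smooth metrics satisfying
\eqref{eq:main} are dense in the $C^1$ topology.
\item[(iv)] If $g$ satisfies \eqref{eq:main}, then at every interior point, and
for every $n$, some nonzero eigenfunction of frequency $\lambda_n$ vanishes to
order at least $\lfloor\lambda_n/(2\varphi(\lambda_n))\rfloor$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i)--(iii), we apply Theorem~\ref{thm:main} to a suitable metric with a flat
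cylinder. A flat torus already contains one. Near a simple closed geodesic of a
hyperbolic surface, the metric is $\dd s^2+\cosh^2s\,\dd\theta^2$. Replacing
$\cosh s$ near $0$ by a smooth positive convex function that is constant near $0$
gives (ii). For (iii), every metric has a simple closed geodesic, near which it
reads $\dd s^2+j(s,\theta)^2\dd\theta^2$ with $j=1+O(s^2)$. Replacing $j$ by
$1+(1-\beta(s/\varepsilon))(j-1)$ creates a flat cylinder and changes the metric
by $O(\varepsilon)$ in $C^1$.

For (iv), the lowest-order Taylor term of an eigenfunction is a harmonic
polynomial in two variables. Vanishing to order $i\ge1$ therefore imposes at most
$2i-1$ linear conditions, as in \cite{besson}.
\end{proof}

\begin{remark}
Taking $\varphi$ to grow like $\log\log\lambda$ in (i) and (ii) shows that
B\'erard's bound $O(\lambda/\log\lambda)$ is unstable under small smooth
perturbations. Part (iv) shows that the bound $O(\lambda)$ of Donnelly and
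Fefferman \cite{df} on the order of vanishing is sharp up to the factor $\varphi$,
on every closed surface and at all points of one metric.
\end{remark}

\section{Concluding remarks}

We have used a frequency-dependent capacitance matrix to turn clusters of order
$\lambda$ quasimodes into exact eigenspaces, at infinitely many frequencies of one
smooth metric. For aperiodic metrics, this settles the growth of multiplicities on
every closed surface: they are $o(\lambda)$, and no better bound holds. For
arbitrary smooth metrics, it determines the maximal growth up to an arbitrarily
slowly growing factor.

Our argument does not remove this last factor, because the constant $c$ in
\eqref{eq:dim} tends to zero as the bands shrink. We do not know whether
$\limsup m_g(\lambda)/\lambda$ can be positive on a closed surface other than the
sphere or the projective plane. The construction gives no information on
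real-analytic or negatively curved metrics. It is also specific to surfaces. In
dimension $d\ge3$, products of spherical harmonics of degree $\ell$ span a space of
dimension $O(\ell^d)$, while the reduced matrix has order $\ell^{2d-2}$ entries, so
Lemma~\ref{lem:products} fails.

\appendix

\section{Products of spherical harmonics}

In this appendix, we prove Lemma~\ref{lem:products}. Let $\mc H_j$ be the space of
real spherical harmonics of degree $j$ on the unit sphere, let $\Pi_j$ be the
orthogonal projection onto it, and let $P_j$ be the Legendre polynomial. We use the
formula of Adams \cite{adams}: for $0\le j\le\ell$,
\begin{equation}\label{eq:adams}
  \int_{-1}^1P_\ell(t)^2P_{2j}(t)\,\dd t
  =\frac{2}{2\ell+2j+1}\,\frac{A_j^2A_{\ell-j}}{A_{\ell+j}},\qquad
  A_i:=4^{-i}\binom{2i}{i}.
\end{equation}

\begin{proposition}\label{prop:app}
Let $\ell\ge1$. The map $v\mapsto\Pi_\ell v\Pi_\ell$ is a bijection from
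$\mc V:=\bigoplus_{j=0}^\ell\mc H_{2j}$ onto the symmetric operators on
$\mc H_\ell$, and
\[
  \|v\|_{L^2}^2\le16\pi\,\|\Pi_\ell v\Pi_\ell\|_{\mathrm{HS}}^2\qquad(v\in\mc V).
\]
\end{proposition}

\begin{proof}
The kernel of $\Pi_\ell$ is $\frac{2\ell+1}{4\pi}P_\ell(x\cdot x')$, so
\[
  \|\Pi_\ell v\Pi_\ell\|_{\mathrm{HS}}^2
  =\Bigl(\frac{2\ell+1}{4\pi}\Bigr)^2
  \iint v(x)v(x')P_\ell(x\cdot x')^2\,\dd x\,\dd x' .
\]
By the Funk--Hecke formula, this equals $\sum_jc_j\|\Pi_{2j}v\|^2$, where
\[
  c_j=\frac{(2\ell+1)^2}{8\pi}\int_{-1}^1P_\ell^2P_{2j}\,\dd t .
\]
The sequence $A_i$ is decreasing and $A_\ell\ge1/(2\sqrt\ell)$. Hence
\eqref{eq:adams} gives
\[
  c_j\ge\frac{(2\ell+1)^2}{8\pi}\cdot\frac{2}{4\ell+1}\cdot\frac1{4\ell}
  \ge\frac1{16\pi}.
\]
This proves the estimate and injectivity. Both spaces have dimension
$(\ell+1)(2\ell+1)$, so the map is bijective.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:products}]
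After rescaling the sphere, $\mc H$ is the subspace of $\mc H_\ell$ fixed by the
rotation of order $q$. Extend $S$ by zero on the orthogonal complement of $\mc H$,
and let $v_S\in\mc V$ be the unique function with $\Pi_\ell v_S\Pi_\ell=S$. By
uniqueness, $v_S$ is invariant under every rotation that commutes with $S$. It
therefore descends to $\Sigma$, and it depends only on $s$ when $S$ commutes with
all translations in $\theta$. Finally, $v_S$ has degree at most $2\ell$, and
$\|S\|_{\mathrm{HS}}\le(2\ell+1)^{1/2}\|S\|$. The Sobolev embedding and
Proposition~\ref{prop:app} give
\[
  \|v_S\|_{C^j}\le C_j\|v_S\|_{H^{j+3/2}}
  \le C_j\ell^{j+3/2}\|v_S\|_{L^2}\le C_j\ell^{j+2}\|S\| . \qedhere
\]
\end{proof}

\end{document}
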